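\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\Q}{{\sf Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bp}{{\bf p}}
\newcommand{\no}[1]{\|#1\|_{H_\rho^1}}
\newcommand{\nt}[1]{\|#1\|_{H_\rho^2}}

\title{\Large\sf Classification of radial type II blowup\\ for the six dimensional energy critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the radial type II blowup solutions of $u_t=\Delta u+|u|u$ in $\R^6\times(0,T)$, with no assumption on the energy. Up to sign, each of them is a tower of $J\geq1$ ground states placed on the ODE solution:
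\[
u(x,t)\approx\frac{1}{T-t}+\sum_{j=1}^J(-1)^j\lambda_j(t)^{-2}\Q(\lambda_j(t)^{-1}x).
\]
The largest scale $\lambda_1$ is asymptotic to a constant multiple of either $(T-t)^{\frac54}|\log(T-t)|^{-\frac{15}{8}}$ or $(T-t)^{\frac54}$. The other scales satisfy $\log\lambda_j\sim-\frac54\int^t\lambda_{j-1}^{-2}$. Conversely, both laws for $\lambda_1$ occur for every $J$. In particular there are solutions whose $L^\infty$ norm grows like an iterated exponential of any given height in finite time. The solution constructed by Harada is the case $J=1$ with the first law.
\end{abstract}

\section{Introduction}
We consider the Cauchy problem
\begin{equation}\label{1.1}
\begin{cases}
u_t=\Delta u+|u|^{p-1}u & \text{in }\R^n\times(0,T),\\
u(x,0)=u_0(x) & \text{on }\R^n
\end{cases}
\end{equation}
with $u_0\in L^\infty(\R^n)$. If the maximal existence time $T$ is finite, then $\|u(t)\|_\infty\to\infty$ as $t\to T$. The blowup is called type I when $(T-t)^{\frac1{p-1}}\|u(t)\|_\infty$ stays bounded, and type II otherwise.

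Which type occurs depends on the position of $p$ relative to $p_{\rm S}=\frac{n+2}{n-2}$ and to the Joseph--Lundgren exponent $p_{\rm JL}$. There is no type II blowup for $p<p_{\rm S}$ (\cite{GK87,GMS}). Matano and Merle \cite{MM} excluded it for radial solutions when $p_{\rm S}<p<p_{\rm JL}$ (on $\R^n$, under an additional hypothesis), and for positive radial solutions when $p=p_{\rm S}$. Herrero and Vel\'azquez \cite{HV94} found type II solutions for $p>p_{\rm JL}$.

For $p=p_{\rm S}$, Filippas, Herrero and Vel\'azquez \cite{FHV} predicted sign changing type II solutions in dimensions $3\leq n\leq6$. They were constructed for $n=3$ in \cite{dPMWZZ}, for $n=4$ in \cite{Schweyer} and for $n=5$ in \cite{dPMW,Harada5}. In these dimensions the prediction consists of a sequence of rates. For $n=6$ the list recorded in \cite{Harada6} has the single entry
\begin{equation}\label{1.2}
\|u(t)\|_\infty\sim(T-t)^{-\frac52}|\log(T-t)|^{\frac{15}4}.
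\end{equation}
Harada \cite{Harada6} constructed a radial solution with this rate and showed that its local energy tends to $-\infty$. He left open whether any other rate is possible for $n=6$.

Several classification theorems have been proved for $p=p_{\rm S}$. The flow near the ground state is described in \cite{CMR} for $n\geq7$ and in \cite{HaradaD} for $n=6$; type II blowup does not occur there. Wang and Wei \cite{WW} ruled it out for positive solutions when $n\geq7$. For radial solutions which stay bounded in $\dot H^1$, Aryan \cite{Aryan} proved the soliton resolution. Such solutions were then classified by K.~Kim and Merle \cite{KM} for $n\geq7$ and by Jeong and T.~Kim \cite{JK} for $n=6$. They are all global, and they may form bubble towers in infinite time (see also \cite{dPMWtower}). For $n=3,4,5$, an $\dot H^1$ bounded radial solution has at most one bubble \cite{TKim}.

By \cite{JK}, every radial finite time blowup in dimension six is unbounded in $\dot H^1$, so these theorems do not describe it. In this paper we determine all radial type II blowups for $n=6$, and we show that every behavior in our list occurs.

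\section{Main result}
From now on $n=6$ and $p=2$. We write
\[
\Q(y)=\Big(1+\frac{|y|^2}{24}\Big)^{-2},\qquad
\Q_\lambda(x)=\lambda^{-2}\Q\Big(\frac x\lambda\Big),\qquad
E(u)=\int_{\R^6}\Big(\frac12|\nabla u|^2-\frac13|u|^3\Big)dx.
\]
The selfsimilar variables are $z=x/\sqrt{T-t}$ and $\tau=-\log(T-t)$. We denote by $H^1_\rho$ the Sobolev space in $z$ with the weight $\rho=e^{-|z|^2/4}$, and by $\log^{(k)}$ the $k$-fold iterated logarithm.

\begin{thm}\label{Thm1}
Let $n=6$, $p=p_{\rm S}$ and let $u_0\in L^\infty(\R^6)$ be radial. Assume that the solution of \eqref{1.1} has a type II blowup at $T<\infty$. Then there are an integer $J\geq1$, a sign $\iota\in\{\pm1\}$, a constant $L>0$ and positive $C^1$ functions $\lambda_1,\dots,\lambda_J$ on some interval $[t_0,T)$ such that the following hold as $t\to T$.
\begin{enumerate}[\rm(i)]
\item The solution has the form
\[
\iota u(x,t)=\frac{1+\varphi(z,\tau)}{T-t}+\sum_{j=1}^J(-1)^j\Q_{\lambda_j(t)}(x),
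\qquad \no{\varphi(\tau)}\to0.
\]
\item One of the following alternatives holds, with some $c>0$ in the second$:$
\begin{align*}
&{\rm(A)}\quad \lambda_1=(L+o(1))(T-t)^{\frac54}|\log(T-t)|^{-\frac{15}8},
&&\Big\|\varphi+\frac{|z|^2-12}{8\tau}\Big\|_{H^1_\rho}=O(\tau^{-\frac32}),\\
&{\rm(B)}\quad \lambda_1=(L+o(1))(T-t)^{\frac54},
&&\no{\varphi}=O(e^{-c\tau}).
\end{align*}
\item For $2\leq j\leq J$, we have $\lambda_j/\lambda_{j-1}\to0$ and
\[
\log\lambda_j(t)=-\Big(\frac54+o(1)\Big)\int_{t_0}^t\frac{ds}{\lambda_{j-1}(s)^2}.
\]
\item $\|u(t)\|_\infty=(1+o(1))\lambda_J(t)^{-2}$. If $J\geq2$, then
\[
\log^{(J-1)}\|u(t)\|_\infty=\Big(\frac53+o(1)\Big)\frac{T-t}{\lambda_1(t)^2}.
\]
\item If in addition $u_0\in\dot H^1(\R^6)$, then $E(u(t))\to-\infty$.
\end{enumerate}
\end{thm}

\begin{thm}\label{Thm2}
Let $J\geq1$, $\iota\in\{\pm1\}$, $L>0$ and one of the alternatives {\rm(A)}, {\rm(B)} be given. There is a radial $u_0\in H^1(\R^6)\cap L^\infty(\R^6)$ whose solution has a type II blowup in finite time and satisfies the conclusions of Theorem {\rm\ref{Thm1}} with these data.
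\end{thm}

\begin{rem}
With $s=T-t$, the complete list of radial type II rates for $n=6$ is therefore
\[
\begin{array}{c|c|c}
 & {\rm(A)} & {\rm(B)}\\ \hline
\rule{0pt}{5mm} J=1:\ \ \|u(t)\|_\infty\sim & L^{-2}s^{-\frac52}|\log s|^{\frac{15}4} & L^{-2}s^{-\frac52}\\[1mm]
J\geq2:\ \ \log^{(J-1)}\|u(t)\|_\infty\sim & \frac53L^{-2}s^{-\frac32}|\log s|^{\frac{15}4} & \frac53L^{-2}s^{-\frac32}
\end{array}
\]
The upper left entry is \eqref{1.2}. The other entries answer the question in {\rm\cite{Harada6}}. To our knowledge, the solutions with $J\geq2$ are the first bubble towers for \eqref{1.1} that form in finite time.
\end{rem}

\begin{rem}
We do not treat nonradial solutions. For $j\geq2$ we determine $\log\lambda_j$, and not $\lambda_j$ itself, up to a factor $1+o(1)$.
\end{rem}

The proof replaces $E$ by the weighted energy of Giga and Kohn \cite{GK85,GK87}, which stays bounded even when $E\to-\infty$. Near a tower, its dissipation controls the remainder and the interaction of the bubbles. This idea is due to K.~Kim and Merle \cite{KM} for the energy $E$. Its six dimensional form, with a logarithmically large correction in the modulation equation, is in \cite{JK}, where the law (iii) was obtained for global solutions. We carry this estimate over to selfsimilar variables, with a nonzero constant background and its neutral mode, and we use it to prove the convergence to a tower as well. The alternatives (A) and (B) correspond to the dichotomy of Filippas and Kohn \cite{FK} and Herrero and Vel\'azquez \cite{HV93} for type I blowup. Theorem \ref{Thm2} follows from the same estimates and a degree argument.

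Sections \ref{S5} and \ref{S6} contain the estimates near a tower. Section \ref{S7} applies them to an arbitrary radial solution, and Section \ref{S8} to a finite dimensional family of initial data. The proofs are completed in Section \ref{S9}.

\section{Preliminary}
\subsection{Notations}
We write $k_1\lesssim k_2$ or $k_1=O(k_2)$ for an inequality with a constant factor. The letter $n$ is now used as the index of sequences. Put $f(u)=|u|u$. It satisfies
\begin{equation}\label{3.1}
|f(x+y)-f(x)-2|x|y|\leq y^2,\qquad
\Big|f\Big(\sum_i x_i\Big)-\sum_i f(x_i)\Big|\leq2\sum_{i<l}|x_i||x_l|.
\end{equation}
Using the first inequality for $|y|\leq|x|$ and the second for $|y|>|x|$, we get
\begin{equation}\label{3.2}
|f(x+y)-f(x)-f(y)-2|x|y|\leq4|y|\min\{|x|,|y|\}.
\end{equation}
We also put $N(\psi)=f(1+\psi)-1-2\psi$. Then
\begin{equation}\label{3.3}
|N(\psi)|\leq\psi^2,\qquad|N'(\psi)|\leq2|\psi|,\qquad|N(\psi)-\psi^2|\leq2|\psi|^3.
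\end{equation}

\subsection{Linearization around the ground state}
Let $H_y=\Delta_y+2\Q$ and $\Lambda=2+y\cdot\nabla_y$. We use three standard facts.
\begin{enumerate}[(Q1)]
\item The nonzero radial solutions of $\Delta V+f(V)=0$ in $\dot H^1(\R^6)$ are $\pm\Q_\lambda$.
\item The radial solutions of $H_yG=0$ in $\R^6\setminus\{0\}$ are spanned by $\Lambda\Q$ and a function which behaves like $|y|^{-4}$ at the origin.
\item If $G\in\dot H^1(\R^6)$ is radial and $\int G\Q^2dy=0$, then $\int(|\nabla G|^2-2\Q G^2)dy\geq0$, with equality only for $G\in\R\Lambda\Q$ (\cite{BE}).
\end{enumerate}
The substitution $s=|y|^2/24$ gives
\[
\frac{\|\Q\|_2^2}{\|\Lambda\Q\|_2^2}
=\frac{\int_0^\infty s^2(1+s)^{-4}ds}{4\int_0^\infty(1-s)^2s^2(1+s)^{-6}ds}
=\frac{1/3}{8/15}.
\]
Hence an integration by parts shows
\begin{equation}\label{3.4}
\int2\Q\,\Lambda\Q\,dy=-2\|\Q\|_2^2=-\frac54\|\Lambda\Q\|_2^2.
\end{equation}
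We fix a radial $Z\in C_c^\infty(\R^6\setminus\{0\})$ with $\int Z\Q\,dy=0$ and $\int Z\Lambda\Q\,dy=1$.

\subsection{Weighted spaces}
Let $r=|z|$ and $A_z=\Delta_z-\frac z2\cdot\nabla_z$. The inner product and the norm of $L^2_\rho=L^2(\rho\,dz)$ are denoted by $(\cdot,\cdot)_\rho$ and $\|\cdot\|_\rho$. We set
\[
\no g^2=\|g\|_\rho^2+\|\nabla g\|_\rho^2,\qquad\nt g=\|g\|_\rho+\|A_zg\|_\rho.
\]
The embeddings $H^2_\rho\subset H^1_\rho\subset L^2_\rho$ are compact. We have $\|A_zg\|_\rho^2=\|\nabla^2g\|_\rho^2+\frac12\|\nabla g\|_\rho^2$ and $\|rg\|_\rho\lesssim\no g$. Together with the Hardy inequalities, these give
\begin{equation}\label{3.5}
\|(r+r^{-1})g\|_\rho\lesssim\no g,\qquad\|(r^2+r^{-2})g\|_\rho\lesssim\nt g.
\end{equation}
For radial $g$ we also have
\begin{equation}\label{3.6}
r^2|g(z)|\leq C_R\no g\qquad\text{for }r\leq R.
\end{equation}
On radial functions, the eigenvalues of $-A_z$ are $0,1,2,\dots$, and they are simple. The first eigenfunctions are
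\[
h_0=1,\qquad h_1=r^2-12,\qquad h_2=r^4-32r^2+192.
\]
From $h_1^2=h_2+8h_1+48$ we obtain
\begin{equation}\label{3.7}
(h_1^2,h_1)_\rho=8\|h_1\|_\rho^2.
\end{equation}
For $1<q<2$, the semigroup $e^{sA_z}$ is a contraction on $L^q_\rho$, and it maps $L^q_\rho$ boundedly into $L^2_\rho$ for large $s$ (\cite{Nelson}). Let $\Pi$ be the orthogonal projection which removes the $h_0$ and $h_1$ components. The spectral gap in $L^2_\rho$ then yields, for radial $\psi$,
\begin{equation}\label{3.8}
\|e^{s(A_z+1)}\Pi\psi\|_{L^q_\rho}\lesssim e^{-s}\|\psi\|_{L^q_\rho}\qquad(s\geq0).
\end{equation}

\subsection{The Giga--Kohn energy}
The function $w(z,\tau)=(T-t)u(x,t)$ solves
\begin{equation}\label{3.9}
w_\tau=\cF(w):=A_zw-w+f(w).
\end{equation}
Our solutions are bounded on compact time intervals. After the initial time they are $C^1$ with values in $H^1_\rho$ and continuous with values in $H^2_\rho$. Put
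\[
\cE(w)=\frac12\no w^2-\frac13\int|w|^3\rho\,dz,\qquad D=\|\cF(w)\|_\rho.
\]
Along a solution,
\begin{equation}\label{3.10}
\frac{d}{d\tau}\cE(w)=-D^2,\qquad
\frac12\frac{d}{d\tau}\|w\|_\rho^2=-2\cE(w)+\frac13\int|w|^3\rho\,dz.
\end{equation}
We quote two results of Giga and Kohn, which do not need radial symmetry.
\begin{enumerate}[(G1)]
\item If $w$ exists on $[\tau_0,\infty)$, then $\cE(w(\tau))\geq0$ and $\|w(\tau)\|_\rho^3\lesssim\cE(w(\tau_0))$ for $\tau\geq\tau_0$ (\cite{GK87}). Indeed, otherwise \eqref{3.10} and Jensen's inequality force $\|w\|_\rho$ to blow up.
\item For $p\leq p_{\rm S}$, the bounded stationary solutions in selfsimilar variables are constant (\cite{GK85}). In our case they are $0$ and $\pm1$.
\end{enumerate}
Bounds of the following kind go back to \cite{MM}. The proof uses a point selection as in \cite{PQS}.

\begin{lem}\label{L3.1}
Let $u$ be a radial solution of \eqref{1.1} on $[0,T)$, $T<\infty$. There is $M>0$ such that $\min\{|x|^2,T-t\}\,|u(x,t)|\leq M$. In particular $|w|\leq M$ for $r\geq1$.
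\end{lem}

\begin{proof}
The functions $u(T/4)$ and $\nabla u(T/4)$ are bounded. We apply (G1) in the selfsimilar variables centered at $(x,t+\ell^2)$, starting from the time $T/4$. This gives
\begin{equation}\label{3.11}
\int_{B_\ell(x)}u(x',t)^2dx'\leq C\ell^2\qquad\text{for }x\in\R^6,\ t\geq T/2,\ \ell^2\leq T-t.
\end{equation}
Put $\ell(x,t)=\min\{|x|,\sqrt{T-t}\}$. For $t_1<T$, let $K$ be the supremum of $\ell^2|u|$ over $\R^6\times[0,t_1]$, and choose $(x,t)$ where $\ell^2|u|\geq K/2$. We may assume $t\geq T/2$ and $K\geq4$.

Write $\ell=\ell(x,t)$ and $s=\ell K^{-1/2}$. Then $|u|\leq4s^{-2}$ on $B_s(x)\times[t-s^2,t]$. The interior gradient estimate and the radial symmetry give $|u(x',t)|\geq s^{-2}/4$ whenever $||x'|-|x||\leq cs$. Since $\ell\leq|x|$, this shell meets $B_\ell(x)$ in a set of measure at least $c's\ell^5$. So \eqref{3.11} implies $K^{3/2}\ell^2=s^{-3}\ell^5\lesssim\ell^2$. Hence $K$ is bounded independently of $t_1$.
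\end{proof}

\section{Formal derivation of blowup speed}
This section explains the rates and is not used in the proofs. Suppose that $u\approx\pm\Q_\lambda+b(t)$ for $|x|\sim\lambda$. Projecting the equation on $\Lambda\Q$ and using \eqref{3.4}, we find
\[
\frac{\dot\lambda}{\lambda}=\pm\frac54b(t).
\]
A bubble thus shrinks when it stands on a background of the opposite sign.

For the largest bubble, the background is $(T-t)^{-1}(1+ah_1(0))$. By \eqref{3.7} the coefficient $a$ obeys $da/d\tau\approx8a^2$. So either $a\approx-1/(8\tau)$, which is the case considered in \cite{FHV,Harada6}, or $a$ is negligible. These give (A) and (B).

For a second bubble, the background is the value $-\lambda_1^{-2}$ of the first bubble at the origin. Since $\int^T\lambda_1^{-2}dt=\infty$, the second bubble also collapses exactly at the time $T$. The same step can be repeated any number of times.

\section{Formulation}\label{S5}
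\subsection{Setting}
Fix $\kappa\in\{0,1\}$, an integer $J\geq0$, signs $\iota_1,\dots,\iota_J$ and a number $M>0$. In Sections \ref{S5} and \ref{S6}, constants may depend on $J$ and $M$. For scales $\mu_1,\dots,\mu_J>0$ we put $Q_j=\Q_{\mu_j}(z)$, and we use the conventions $\mu_0=1$, $\mu_{J+1}=0$. A radial function $w\in H^1_\rho$ is decomposed as
\begin{equation}\label{5.1}
w=U+g,\qquad U=B+\sum_{j=1}^J\iota_jQ_j,\qquad B=\kappa+ah_1,\qquad
a=\kappa\frac{(w-1,h_1)_\rho}{\|h_1\|_\rho^2}.
\end{equation}
We measure the distance to a tower by $d$, and the size of the interactions by $m$:
\[
d^2=\no g^2+|a|^3+\sum_{j=1}^J\Big(\frac{\mu_j}{\mu_{j-1}}\Big)^2,\qquad
m=a^2+\sum_{j=1}^J\frac{\mu_j}{\mu_{j-1}^2}.
\]
Note that $m$ need not be small when $d$ is. In Sections \ref{S5} and \ref{S6}, $o(1)$ denotes a quantity which tends to zero with $d$. We select the scales by the conditions
\begin{equation}\label{5.2}
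F_j:=\mu_j^{-4}\int g(z)Z(z/\mu_j)\,dz=0\qquad(1\leq j\leq J).
\end{equation}

\begin{lem}\label{L5.1}
If $d$ is small enough for some choice of the scales, then we can change each $\log\mu_j$ by $O(\max_i|F_i|)=O(\no g)$ so that \eqref{5.2} holds. There is $\delta_0>0$ such that at most one choice satisfies both \eqref{5.2} and $d<\delta_0$. This choice is a $C^1$ function of $w\in H^1_\rho$.
\end{lem}

\begin{proof}
By \eqref{3.6}, $|F_j|\lesssim\no g$. The normalization of $Z$ and the separation of the scales give $\pa F_j/\pa\log\mu_i=\iota_j\delta_{ij}+o(1)$. Existence, local uniqueness and regularity follow from the implicit function theorem. If two choices both have small $d$, then the two sums of bubbles are close in $H^1_\rho$. Hence the ratios of the corresponding scales are close to $1$, and local uniqueness applies.
\end{proof}

Let $\cT$ be the set of radial $w\in H^1_\rho$ such that $|w|\leq M$ for $r\geq1$, and \eqref{5.2} holds with $d<\delta_0$. We decrease $\delta_0$ finitely many times below. For $w\in\cT$ we always use this choice of the scales. We put
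\[
\zeta_j=\mu_j^{-4}(\Lambda\Q)(z/\mu_j),\qquad
U_j=B+\sum_{i<j}\iota_iQ_i,\qquad
\cL=A_z+2\kappa-1+2\sum_jQ_j.
\]
Then $\pa Q_j/\pa\mu_j=-\mu_j\zeta_j$ and $(\Delta+2Q_j)\zeta_j=0$. Moreover
\begin{equation}\label{5.3}
Q_j\leq\mu_j^{-2},\qquad
\mu_j^{-2}Q_j+|\zeta_j|+r|\nabla\zeta_j|\lesssim(\mu_j+r)^{-4},\qquad
\|Q_j\|_2+\mu_j^2\|\zeta_j\|_2\lesssim\mu_j.
\end{equation}
The definition of $a$ implies
\begin{equation}\label{5.4}
\kappa|(g,h_1)_\rho|\lesssim\mu_1^2.
\end{equation}
A direct computation gives
\begin{equation}\label{5.5}
\cF(U)=\cF(B)-\frac12\sum_i\iota_i\mu_i^2\zeta_i+I,\qquad
I=f(U)-f(B)-\sum_if(\iota_iQ_i).
\end{equation}
Here $\cF(B)=N(ah_1)$. For $i<l$ we have $\|Q_iQ_l\|_\rho\lesssim\mu_l\mu_i^{-2}$, and also $\|BQ_l\|_\rho\lesssim\mu_l$. So \eqref{3.1} and \eqref{3.3} show
\begin{equation}\label{5.6}
\|\cF(U)\|_\rho\lesssim m.
\end{equation}

We next claim that
\begin{equation}\label{5.7}
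|g|+\Big||U|-\kappa-\sum_jQ_j\Big|\leq o(1)(r^{-2}+r^2)\qquad\text{for }w\in\cT.
\end{equation}
For $r\leq R$ the function $g$ is estimated by \eqref{3.6}. For $r\geq R\geq1$ we have $|g|\lesssim(R^{-2}+|a|)r^2$, and $R$ is arbitrary. The second term is at most $|ah_1|+2\sum_{0\leq i<l}\min\{Q_i,Q_l\}$, where we put $Q_0=1$. Since $\min\{Q_i,Q_l\}\leq\sqrt{Q_iQ_l}\lesssim\mu_l\mu_i^{-1}r^{-2}$, the claim follows.

From \eqref{3.1}, \eqref{3.5} and \eqref{5.7} we obtain
\begin{equation}\label{5.8}
\|\cF(w)-\cF(U)-\cL g\|_\rho+\|g^2\|_\rho\leq o(1)\nt g.
\end{equation}

\subsection{Coercivity of the linearized operator}
\begin{lem}\label{L5.2}
Let all the ratios $\mu_j/\mu_{j-1}$ be small, and let $g$ be a radial function satisfying \eqref{5.2}.
\begin{enumerate}[\rm(i)]
\item If $g\in H^2_\rho$, then $\nt g\lesssim\|\cL g\|_\rho+\kappa|(g,h_1)_\rho|$.
\item If $\kappa=1$, $g\in H^1_\rho$ and $(g,Q_j^2)_\rho=0$ for all $j$, then
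\[
-(\cL g,g)_\rho\geq c\no g^2-C(g,h_0)_\rho^2-C(g,h_1)_\rho^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We argue by contradiction along a sequence with $\mu_j/\mu_{j-1}\to0$, and pass to subsequences freely.

(i) Suppose that $\nt{g_n}=1$ and that the right-hand side tends to zero. Then $g_n\to g_\infty$ weakly in $H^2_\rho$ and strongly in $L^2_\rho$. The limit satisfies $(A_z+2\kappa-1)g_\infty=0$ and $\kappa(g_\infty,h_1)_\rho=0$, so it vanishes.

For fixed $j$, the functions $\mu_jg_n(\mu_jy)$ are bounded in $H^2_{\rm loc}$. Their limit $G$ solves $H_yG=0$ in $\R^6\setminus\{0\}$, and it satisfies $|y|^{-2}G\in L^2$ and $\int GZ\,dy=0$. By (Q2), $G=0$. Since $|y|^2\Q(y)$ tends to zero at $0$ and at $\infty$, \eqref{3.5} now gives $\|Q_jg_n\|_\rho\to0$. Hence $\|A_zg_n\|_\rho\to0$, a contradiction.

(ii) Suppose that $\no{g_n}=1$, $\limsup-(\cL g_n,g_n)_\rho\leq0$ and $(g_n,h_i)_\rho\to0$ for $i=0,1$. Let $g_\infty$ be the weak limit of $g_n$, and let $G_j\in\dot H^1$ be the local weak limit of $\mu_j^2g_n(\mu_jy)$. By local compactness and \eqref{3.5},
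\[
\|g_n\|_\rho\to\|g_\infty\|_\rho,\qquad
\int Q_jg_n^2\rho\,dz\to\int\Q G_j^2dy,\qquad
\int G_j\Q^2dy=\int G_jZ\,dy=0.
\]
We use the lower semicontinuity of the Dirichlet integral on disjoint annuli to get
\[
0\geq\|\nabla g_\infty\|_\rho^2-\|g_\infty\|_\rho^2+\sum_j\int(|\nabla G_j|^2-2\Q G_j^2)dy.
\]
Since $g_\infty$ is orthogonal to $h_0$ and $h_1$, this inequality and (Q3) force $g_\infty=0$ and $G_j=0$. But then $-(\cL g_n,g_n)_\rho\to1$, a contradiction.
\end{proof}

\section{Inner region}\label{S6}
\subsection{Projection on the neutral modes}
Put $\Gamma_j=\mu_{j-1}^{-1}+\mu_{j+1}\mu_j^{-2}$. Then $\mu_j\Gamma_j\leq2d$ and $\Gamma_j\leq\mu_{j-1}^{-1}+m$.

\begin{lem}\label{L6.1}
Let $w\in\cT\cap H^2_\rho$. For $1\leq j\leq J$,
\begin{equation}\label{6.1}
(\cF(w),\zeta_j)_\rho=-\iota_j\|\Lambda\Q\|_2^2\Big(\frac12+\frac54\iota_jU_j(0)\Big)
+O\Big(\Gamma_j(m+\nt g)+\int g^2|\zeta_j|\rho\,dz\Big).
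\end{equation}
If $\kappa=1$ and $\sigma=\no g+\mu_1$, then
\begin{equation}\label{6.2}
(\cF(w),h_1)_\rho=8\|h_1\|_\rho^2a^2+O(|a|^3+|a|\sigma+\sigma^2).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{5.3} and scaling,
\begin{equation}\label{6.3}
\int\frac{Q_i\,dz}{(\mu_j+r)^4}\lesssim
\begin{cases}1&(i<j),\\ \mu_i^2\mu_j^{-2}&(i>j),\end{cases}
\qquad
\Big\|\frac{r^2Q_i}{(\mu_j+r)^4}\Big\|_2\lesssim
\begin{cases}\mu_i^{-1}&(i<j),\\ \mu_i^2\mu_j^{-3}&(i>j).\end{cases}
\end{equation}
We use the first bound and $|\zeta_i|\lesssim\mu_i^{-2}Q_i$ for $i\neq j$, and $0\leq1-\rho\leq r$ for $i=j$. This gives
\begin{equation}\label{6.4}
(\mu_i\zeta_i,\zeta_j)_\rho=\delta_{ij}\mu_j^{-1}\|\Lambda\Q\|_2^2+O(\Gamma_j).
\end{equation}

We start with the terms containing $g$. From \eqref{3.1},
\[
(\cF(w)-\cF(U),\zeta_j)_\rho=(g,(A_z-1+2|U|)\zeta_j)_\rho+O\Big(\int g^2|\zeta_j|\rho\,dz\Big).
\]
Since $(\Delta+2Q_j)\zeta_j=0$, we have
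\[
|(A_z-1+2|U|)\zeta_j|\lesssim\Big(1+r^2+\sum_{i\neq j}Q_i\Big)(\mu_j+r)^{-4}.
\]
By the second bound in \eqref{6.3}, the linear term is $O(\Gamma_j\|r^{-2}g\|_\rho)=O(\Gamma_j\nt g)$.

We turn to the three terms of \eqref{5.5}. The first contributes $O(a^2)$. By \eqref{6.4} and $\mu_i\leq m$, the second contributes $-\frac12\iota_j\|\Lambda\Q\|_2^2+O(\Gamma_jm)$. For the third, put
\[
I_j=f(U_j+\iota_jQ_j)-f(U_j)-f(\iota_jQ_j).
\]
Then \eqref{3.1} gives
\[
|I-I_j|\rho\leq2\sum_{l\neq j}\Big(|B|+\sum_{i<l}Q_i\Big)Q_l\,\rho\lesssim\sum_{l\neq j}\mu_{l-1}^{-2}Q_l.
\]
We multiply by $|\zeta_j|$ and use \eqref{6.3}. A term with $l<j$ contributes $O(\mu_{l-1}^{-2})$, and $\mu_{l-1}^{-2}\leq m/\mu_l$. A term with $l>j$ contributes $O(\mu_{l-1}^{-2}\mu_l^2\mu_j^{-2})$, and this is $O(m\mu_l\mu_j^{-2})$. Both are $O(\Gamma_jm)$.

It remains to treat $I_j$. From \eqref{3.2} and $|U_j|\rho^{1/2}\lesssim\mu_{j-1}^{-2}$,
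\[
|(I_j-2Q_jU_j,\zeta_j)_\rho|
\lesssim\mu_{j-1}^{-2}\int_0^\infty\min\{\mu_j^2r^{-4},\mu_{j-1}^{-2}\}\,r\,dr
\lesssim\frac{\mu_j}{\mu_{j-1}^3}\leq\Gamma_jm.
\]
Finally $|\nabla(U_j\rho)|\lesssim\mu_{j-1}^{-3}$ and $\int rQ_j|\zeta_j|dz\lesssim\mu_j$. So \eqref{3.4} yields
\[
(2Q_jU_j,\zeta_j)_\rho=-\frac54\|\Lambda\Q\|_2^2\,U_j(0)+O(\mu_j\mu_{j-1}^{-3}).
\]
This proves \eqref{6.1}.

For \eqref{6.2}, write $w-1=ah_1+\psi'$. Then $\|(1+r)\psi'\|_\rho\lesssim\sigma$ by \eqref{3.5} and \eqref{5.3}. Since $(A_z+1)h_1=0$, we have $(\cF(w),h_1)_\rho=(N(ah_1+\psi'),h_1)_\rho$. By \eqref{3.3},
\[
|N(ah_1+\psi')-a^2h_1^2|\lesssim|ah_1|^3+|ah_1\psi'|+\psi'^2.
\]
We conclude by \eqref{3.7}.
\end{proof}

\subsection{Dissipation and energy}
We define the excess energy by
\[
\cG=\cE(w)-\cE(\kappa)-JE(\Q).
\]

\begin{lem}\label{L6.2}
For $w\in\cT\cap H^2_\rho$, we have
\begin{gather}
\nt g+m\lesssim D,\label{6.5}\\
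\cG=-\tfrac12(\cL g,g)_\rho+o(1)\no g^2+O(|a|^3+m^2+m\|g\|_\rho),\label{6.6}\\
|\cG|\lesssim\no g^2+|a|^3+m^2\lesssim|a|^3+D^2.\label{6.7}
\end{gather}
\end{lem}

\begin{proof}
Lemma \ref{L5.2} (i), \eqref{5.4}, \eqref{5.6} and \eqref{5.8} give $\nt g\lesssim D+m$.

We now bound $m$. Note that
\begin{equation}\label{6.8}
\frac12+\frac54\iota_jU_j(0)=
\begin{cases}
\frac12+\frac54\iota_1(\kappa-12a)&(j=1),\\[1mm]
(\frac54\iota_j\iota_{j-1}+o(1))\mu_{j-1}^{-2}&(j\geq2).
\end{cases}
\end{equation}
The number $\frac12+\frac54\iota_1\kappa$ is never zero. So the modulus of \eqref{6.8} is at least $c\mu_{j-1}^{-2}$ for all $j$. We multiply \eqref{6.1} by $\mu_j$, and use $\|\mu_j\zeta_j\|_2\lesssim1$, $\mu_j\Gamma_j\leq2d$ and \eqref{5.8}. This gives
\[
\mu_j\mu_{j-1}^{-2}\lesssim D+o(1)(m+\nt g).
\]
The same bound holds for $a^2$ by \eqref{6.2}, because $\sigma\lesssim\min\{d,\nt g+m\}$. Summing these bounds, we obtain \eqref{6.5}.

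Taylor's formula gives
\[
\cE(w)=\cE(U)-(\cF(U),g)_\rho+\frac12\no g^2-\int|U|g^2\rho\,dz+O\Big(\int|g|^3\rho\,dz\Big).
\]
By \eqref{5.7} and \eqref{3.5}, the last three terms add up to $-\frac12(\cL g,g)_\rho+o(1)\no g^2$. The second term is $O(m\|g\|_\rho)$.

To compute $\cE(U)$, we decrease $\mu_J$ to zero and keep the other parameters fixed. This does not increase $m$, and $|\pa\cE(U)/\pa\mu_J|=|(\cF(U),\mu_J\zeta_J)_\rho|\lesssim m$. The limit of $\cE(U)$ is $\cE(U_J)+E(\Q)$. Hence $\cE(U)=\cE(U_J)+E(\Q)+O(\mu_Jm)$. Repeating this and using $\mu_j\leq m$, we get $\cE(U)=\cE(B)+JE(\Q)+O(m^2)$. Finally $\pa\cE(B)/\pa a=-(N(ah_1),h_1)_\rho=O(a^2)$. This proves \eqref{6.6}, and \eqref{6.7} follows from \eqref{6.5} and \eqref{6.6}.
\end{proof}

\subsection{Equations for the scales}
In the rest of the paper, a dot denotes $d/d\tau$.

\begin{lem}\label{L6.3}
Let $w$ solve \eqref{3.9} and belong to $\cT$ on some time interval. Then
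\begin{gather}
|\dot a|+\sum_j|\dot\mu_j|\lesssim D,\qquad\Big|\frac{d}{d\tau}d^2\Big|\lesssim D^2,\label{6.9}\\
\dot a=8a^2+O(|a|d+d^2).\label{6.10}
\end{gather}
Furthermore $X_j=\log\mu_j-\iota_j\|\Lambda\Q\|_2^{-2}(g,\zeta_j)_\rho$ satisfies
\begin{gather}
|X_j-\log\mu_j|\lesssim d\,|\log\mu_j|^{\frac12},\label{6.11}\\
\dot X_j=\frac12+\frac54\iota_jU_j(0)+O\Big(\frac D{\mu_{j-1}}+D^2\Big).\label{6.12}
\end{gather}
\end{lem}

\begin{proof}
The bound $|\dot a|\lesssim D$ is clear, and \eqref{6.10} follows from \eqref{6.2}. We have
\begin{equation}\label{6.13}
\cF(w)=w_\tau=\dot ah_1-\sum_i\iota_i\dot\mu_i\mu_i\zeta_i+g_\tau.
\end{equation}
Differentiating \eqref{5.2}, we get $\mu_j^{-3}\int g_\tau Z(z/\mu_j)dz=O(d|\dot\mu_j|)$. The function $\mu_j^{-3}Z(z/\mu_j)$ is bounded in $L^2$. Its integral against $\mu_i\zeta_i$ is $\delta_{ij}+o(1)$. So testing \eqref{6.13} with it gives $\sum_j|\dot\mu_j|\lesssim D$, and then $\|g_\tau\|_\rho\lesssim D$. It follows that
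\[
\Big|\frac d{d\tau}\no g^2\Big|=2|(g_\tau,g-A_zg)_\rho|\lesssim D\nt g,\qquad
\Big|\frac d{d\tau}|a|^3\Big|+\sum_j\Big|\frac d{d\tau}\frac{\mu_j^2}{\mu_{j-1}^2}\Big|\lesssim Dm.
\]
With \eqref{6.5}, this proves \eqref{6.9}.

The bound \eqref{6.11} follows from $|(g,\zeta_j)_\rho|\leq\|r^{-1}g\|_\rho\|r\zeta_j\|_\rho$ and $\|r\zeta_j\|_\rho^2\lesssim|\log\mu_j|$.

To prove \eqref{6.12}, observe that
\[
\frac{\pa\zeta_j}{\pa\mu_j}=-\mu_j^{-5}\big[(4+y\cdot\nabla_y)\Lambda\Q\big](z/\mu_j),\qquad
|(4+y\cdot\nabla_y)\Lambda\Q|\lesssim(1+|y|)^{-6}.
\]
Hence $\|r^2\pa\zeta_j/\pa\mu_j\|_2\lesssim1$, and so $(g_\tau,\zeta_j)_\rho=\frac d{d\tau}(g,\zeta_j)_\rho+O(D^2)$. We test \eqref{6.13} with $\zeta_j$ in $L^2_\rho$ and use \eqref{6.4}. The result is
\[
(\cF(w),\zeta_j)_\rho=-\iota_j\|\Lambda\Q\|_2^2\dot X_j+O(\Gamma_jD+D^2).
\]
We compare this with \eqref{6.1}. By \eqref{3.5} and \eqref{6.5}, $\Gamma_j\lesssim\mu_{j-1}^{-1}+D$ and $\int g^2|\zeta_j|\rho\,dz\lesssim D^2$. This gives \eqref{6.12}.
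\end{proof}

\subsection{Pointwise estimate}
\begin{lem}\label{L6.4}
Let $w$ solve \eqref{3.9} and belong to $\cT$ on $[\tau_0,\tau_1]$, with $\int_{\tau_0}^{\tau_1}D^2d\tau\leq1$. Then $\mu_J^2\|w\|_\infty\leq C$ on $[\tau_0,\tau_1]$, where $C$ depends only on $J$, $M$ and a bound for $\|w(\tau_0)\|_\infty$.
\end{lem}

\begin{proof}
We return to $u$ and put $\ell(t)=\mu_J\sqrt{T-t}$. From \eqref{3.6} for $r\leq1$ and $|w|\leq M$ for $r\geq1$,
\begin{equation}\label{6.14}
|u(x,t)|\leq C\ell(t)^{-2}+Cd\,|x|^{-2}.
\end{equation}
Let $K$ be the maximum of $\mu_J^2\|w\|_\infty=\ell^2\|u\|_\infty$, attained at a time $t$, and put $s=\ell(t)K^{-1/2}$. Assume that $K$ is large.

The interval $[t-s^2,t]$ corresponds to a $\tau$-interval of length at most $\mu_J^2/K$. By the local theory, $\|w\|_\infty$ stays bounded for a definite time after $\tau_0$, so this interval lies after $\tau_0$. On it, \eqref{6.9} and the Schwarz inequality show that $\mu_J$ varies by $O(\mu_JK^{-1/2})$. Therefore $|u|\leq4s^{-2}$ in $\R^6\times[t-s^2,t]$, and $|\nabla u(t)|\lesssim s^{-3}$.

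Since $\|u(t)\|_\infty=s^{-2}$, we have $|u(t)|\geq s^{-2}/4$ on a ball of radius $cs$. This ball contains a point with $|x|\geq cs/2$. There \eqref{6.14} gives $\frac14\leq CK^{-1}+C\delta_0$. For small $\delta_0$, this bounds $K$.
\end{proof}

\section{Selfsimilar region}\label{S7}
In this section $u$ is any radial solution which blows up at $T<\infty$, and $M$ is given by Lemma \ref{L3.1}. By (G1) and \eqref{3.10}, $\int^\infty D^2d\tau<\infty$.

\subsection{Convergence to a tower}
\begin{lem}\label{L7.1}
After replacing $u$ by $-u$ if necessary, there are $\kappa\in\{0,1\}$, $J\geq0$ and signs $\iota_j$ such that $w(\tau)\in\cT$ for all large $\tau$, and
\begin{equation}\label{7.1}
d(\tau)^2\lesssim\cG(\tau)=\int_\tau^\infty D^2d\tau'\to0.
\end{equation}
\end{lem}

\begin{proof}
We first decompose $w$ along a sequence, following Struwe \cite{Struwe}. Choose $\tau_n\to\infty$ with $D(\tau_n)\to0$ and put $w_n=w(\tau_n)$. By \eqref{3.10} and (G1),
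\[
\frac13\int|w_n|^3\rho\,dz=2\cE(w_n)+(w_n,\cF(w_n))_\rho\leq C.
\]
So $w_n$ is bounded in $H^1_\rho\cap L^3_\rho$. Along a subsequence, it converges weakly, and locally uniformly in $\R^6\setminus\{0\}$, to a stationary solution of \eqref{3.9}. The limit is bounded for $r\geq1$. It is also bounded near the origin, since $H^1$ solutions of equations with critical growth are locally bounded (\cite{BK}). By (G2) it is a constant $\kappa$, and we may assume $\kappa\in\{0,1\}$.

We extract bubbles inductively. Suppose that we have found scales $\nu_{j,n}\to0$, with mutual ratios tending to $0$ or $\infty$, such that $\nu_{j,n}^2w_n(\nu_{j,n}y)\to\iota_j\Q(y)$ locally uniformly for $y\neq0$. Put
\[
V_n=\kappa+\sum_j\iota_j\Q_{\nu_{j,n}},\qquad v_n=w_n-V_n.
\]
If $\sup_{r\leq1}r^2|v_n|$ does not tend to zero, then $r_n^2|v_n(r_n)|\geq c>0$ along a subsequence. Necessarily $r_n\to0$ and $|\log(r_n/\nu_{j,n})|\to\infty$ for each $j$. So a subsequence of $r_n^2w_n(r_ny)$ converges to a nonzero radial $\dot H^1$ solution of $\Delta V+f(V)=0$. By (Q1) this is a new bubble.

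Each bubble contributes at least $\frac12\|\Q\|_3^3$ to $\int|w_n|^3\rho\,dz$, on disjoint annuli. Hence the process stops after $J\geq0$ steps, and we order the scales. Then $\sup_{r\leq R}r^2|v_n|\to0$ for every $R$, and $v_n$ is uniformly bounded for $r\geq1$. By \eqref{3.5}, $v_n\to0$ in $L^3_\rho$. In the identity
\[
\no{v_n}^2=\big(f(w_n)-f(V_n)-\cF(w_n)+\cF(V_n),\,v_n\big)_\rho,
\]
the four functions in the first entry are bounded in $L^{3/2}_\rho$; for the last one we use \eqref{5.5}. Therefore $v_n\to0$ in $H^1_\rho$. By Lemma \ref{L5.1}, $w_n\in\cT$ for large $n$ and $d(\tau_n)\to0$.

As long as $w$ stays in $\cT$ after $\tau_n$, \eqref{6.9} gives
\[
d(\tau)^2\leq d(\tau_n)^2+C\int_{\tau_n}^\infty D^2d\tau'.
\]
The right-hand side tends to zero as $n\to\infty$. So for large $n$ the solution never leaves $\cT$, and $d(\tau)\to0$. Integrating \eqref{6.9} from $\tau$ to $\infty$, we get $d^2\lesssim\int_\tau^\infty D^2$. Finally $\cG(\tau_n)\to0$ by \eqref{6.7}, and $\dot\cG=-D^2$. This proves \eqref{7.1}.
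\end{proof}

\subsection{Behavior of the neutral mode}
\begin{lem}\label{L7.2}
Assume $\kappa=1$ and $J\geq1$ in Lemma {\rm\ref{L7.1}}. Then one of the following holds$:$
\begin{enumerate}[\rm(A)]
\item $a=-\frac1{8\tau}+O(\tau^{-\frac32})$ and $\cG=O(\tau^{-3})$,
\item $|a|+\cG=O(e^{-c\tau})$ for some $c>0$.
\end{enumerate}
In both cases $\int^\infty D\,d\tau<\infty$.
\end{lem}

\begin{proof}
Since $J\geq1$, we have $d>0$, and so $\cG>0$. By \eqref{6.7}, there is $C_1$ such that $\cG\leq C_1(|a|^3+D^2)$. Together with \eqref{6.10} and \eqref{7.1}, this gives
\begin{align*}
\dot\cG&\leq-\cG/(2C_1)&&\text{if }\cG\geq2C_1|a|^3,\\
\dot a&=8a^2+O(|a|^{\frac52})&&\text{if }\cG\leq2C_1|a|^3.
\end{align*}
At a large time where $\cG=2C_1|a|^3$, both relations hold, so $\cG/|a|^3$ has a negative derivative. Hence one of the two conditions holds for all large $\tau$.

If it is the first, we obtain (B). If it is the second, then $a\neq0$ and $\frac d{d\tau}(-1/a)=8+O(|a|^{1/2})$. Since $a\to0$, this gives $-1/a\sim8\tau$, and then $-1/a=8\tau+O(\tau^{1/2})$. This is (A).

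In both cases $\int_\tau^{2\tau}D\leq(\tau\cG(\tau))^{1/2}\lesssim\tau^{-1}$. We sum over dyadic intervals to get the last assertion.
\end{proof}

\section{Choice of parameters}\label{S8}
We now prepare the proof of Theorem \ref{Thm2}. Fix $J\geq1$, and take $\kappa=1$, $\iota_j=(-1)^j$ and $M=2$. The index $k=1$ corresponds to (A), and $k=2$ to (B). We take a large $\tau_0$, put $T=e^{-\tau_0}$ and $\epsilon=\theta(\tau_0)$, and use the following weights and exponents.
\[
\begin{array}{c|c|c|c|c|c}
 & \theta(\tau) & \omega(\tau) & \gamma & \gamma_1 & \gamma_2\\ \hline
\rule{0pt}{4.5mm}k=1 & (8\tau)^{-1} & \theta^{3/2} & 4/3 & 7/5 & 7/5\\
k=2 & e^{-\tau} & \epsilon^{3/10}\theta^{7/10} & 2/3 & 11/10 & 3/4
\end{array}
\]
After $\tau_0$, we choose $\nu>0$ small depending on $\tau_0$, and put $\nu_1=\nu$, $\nu_j=\nu_{j-1}^4$. Unless stated otherwise, constants in this section do not depend on $\tau_0$ or $\nu$.

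\subsection{Initial data}
Let $\cP\subset\R^{k+J}$ be the open box of parameters $\bp=(\alpha_0,\dots,\alpha_{k-1},\beta_1,\dots,\beta_J)$ with $|\alpha_i|<\epsilon^{\gamma_1}$ and $|\beta_j|<\epsilon^{\gamma_2}$. For $\bp\in\bar\cP$, let $w=w_\bp$ be the solution of \eqref{3.9} with
\begin{equation}\label{8.1}
w(\tau_0)=\max\{1+\phi_\bp,0\}+\sum_{j=1}^J(-1)^j(1+\beta_j)\Q_{\nu_j},\qquad
\phi_\bp=-\epsilon h_k+\sum_{i<k}\alpha_ih_i.
\end{equation}
The first term is Lipschitz and has compact support. The solution depends continuously on $(\bp,\tau)$ in $L^\infty\cap H^1_\rho$. Since $\phi_\bp\leq-\epsilon$ for $r\geq10$, we have
\begin{equation}\label{8.2}
|w(z,\tau_0)|\leq1\qquad\text{for }r\geq10.
\end{equation}
The coordinates to be controlled are
\[
\Phi=(a_0,\dots,a_{k-1},b_1,\dots,b_J),\qquad
a_i=\frac{(w-1,h_i)_\rho}{\|h_i\|_\rho^2},\qquad b_j=(-1)^j(g,Q_j^2)_\rho.
\]
Note that $a_1=a$.

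We record their initial values. The truncation in \eqref{8.1} acts only where $r\geq c\epsilon^{-1/4}$, so its effect in $H^1_\rho\cap L^3_\rho$ is $O(\epsilon^3)$. Since $\int Z\Q\,dy=0$, the quantities $F_j$ computed with the scales $\nu_j$ tend to zero as $\nu\to0$. By Lemma \ref{L5.1}, $\mu_j(\tau_0)/\nu_j\to1$ uniformly in $\bp$. For small $\nu$ we therefore have, at $\tau=\tau_0$,
\begin{equation}\label{8.3}
\|w-1-\phi_\bp\|_\rho\lesssim\epsilon^3,\qquad
\Phi=(\alpha,\|\Q\|_3^3\beta)+O(\epsilon^3),\qquad
d\lesssim\omega(\tau_0)+|\bp|.
\end{equation}
The energy decouples as $\nu\to0$, and
\begin{gather*}
E((1+\beta_j)\Q)=E(\Q)-\Big(\frac{\beta_j^2}2+\frac{\beta_j^3}3\Big)\|\Q\|_3^3,\\
\cE(1+\phi_\bp)=\cE(1)-\frac{\alpha_0^2}2\|h_0\|_\rho^2+\frac{k-1}2\epsilon^2\|h_k\|_\rho^2+O(\epsilon^3).
\end{gather*}
Hence
\begin{equation}\label{8.4}
\cG(\tau_0)\leq C\omega(\tau_0)^2-c(\alpha_0^2+|\beta|^2).
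\end{equation}

Let $\cO$ be the set of $(\bp,\tau_1)\in\cP\times[\tau_0,\infty)$ such that $w_\bp$ exists on $[\tau_0,\tau_1]$, belongs to $\cT$ there, and satisfies on this interval
\begin{equation}\label{8.5}
d<\theta^\gamma,\qquad\sup_{r\geq1}|w|<2,\qquad\mu_j<\mu_{j-1}^3\ \ (j\geq2),\qquad
\begin{cases}|a+\theta|<\theta/2&(k=1),\\ |a|<\theta&(k=2).\end{cases}
\end{equation}
This set is relatively open. By \eqref{8.3} it contains $\cP\times\{\tau_0\}$.

\subsection{A priori estimates}
\begin{lem}\label{L8.1}
Let $(\bp,\tau_1)\in\cO$ and assume that $\Phi=0$ at $\tau=\tau_1$. Then $2\bp\in\cP$, and on $[\tau_0,\tau_1]$
\begin{equation}\label{8.6}
d\leq\frac{\theta^\gamma}2,\qquad\sup_{r\geq1}|w|\leq\frac32,\qquad\mu_j\leq\mu_{j-1}^{10/3}\ \ (j\geq2),\qquad
\begin{cases}|a+\theta|\leq\theta/4&(k=1),\\ |a|\leq\theta/2&(k=2).\end{cases}
\end{equation}
Moreover, for each $S<\infty$, the quantities $\mu_J^{-1}$ and $\|w\|_\infty$ are bounded on $[\tau_0,\min\{\tau_1,S\}]$ by a constant which depends on $S$, $\tau_0$ and $\nu$, but not on $(\bp,\tau_1)$.
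\end{lem}

\begin{proof}
\emph{Step 1. The scales.}
By \eqref{8.5}, $m\lesssim a^2+\mu_1\lesssim d$. So \eqref{6.7} gives $|\cG|\lesssim d^2$, and hence $\int_{\tau_0}^{\tau_1}D^2\leq1$. From \eqref{6.8}, \eqref{6.11}, \eqref{6.12} and Young's inequality,
\begin{equation}\label{8.7}
-2\mu_{j-1}^{-2}-CD^2\leq\dot X_j\leq-0.73\,\mu_{j-1}^{-2}+CD^2,\qquad
1.01\log\mu_j\leq X_j\leq0.99\log\mu_j.
\end{equation}
For $j=1$ this gives $\mu_1\leq\nu^{1/2}e^{-0.7(\tau-\tau_0)}\leq\omega$.

For $j\geq2$, it gives $\frac d{d\tau}(X_j-\frac72X_{j-1})\leq CD^2$. The initial value of $X_j-\frac72X_{j-1}$ tends to $-\infty$ as $\nu\to0$, because $\nu_j=\nu_{j-1}^4$. So $X_j\leq\frac72X_{j-1}$ on $[\tau_0,\tau_1]$, which implies $\mu_j\leq\mu_{j-1}^{10/3}$. In particular
\begin{equation}\label{8.8}
|a|^3+m^2+\sum_j(\mu_j/\mu_{j-1})^2\lesssim\omega^2.
\end{equation}
The lower bound for $\dot X_j$ in \eqref{8.7} bounds $\mu_1^{-1},\dots,\mu_J^{-1}$ one after another on bounded time intervals. With Lemma \ref{L6.4}, this proves the last assertion of the lemma.

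\emph{Step 2. The energy.}
At $\tau=\tau_1$ we have $b_j=0$. Since $a_0=0$, we also have $(g,h_0)_\rho=O(\mu_1^2)$. So Lemma \ref{L5.2} (ii), \eqref{5.4}, \eqref{6.6} and \eqref{8.8} give
\[
d(\tau_1)^2\lesssim\cG(\tau_1)+C_2\,\omega(\tau_1)^2
\]
for some constant $C_2$. By \eqref{6.9}, $d(\tau)^2\leq d(\tau_1)^2+C(\cG(\tau)-\cG(\tau_1))$. Since $\cG$ and $\omega$ are nonincreasing, we obtain
\begin{equation}\label{8.9}
d(\tau)^2\lesssim\cG(\tau)+C_2\,\omega(\tau)^2\qquad\text{for }\tau\in[\tau_0,\tau_1].
\end{equation}
In particular $\cG(\tau_0)\geq-C_2\omega(\tau_0)^2$. Then \eqref{8.4} shows
\begin{equation}\label{8.10}
|\alpha_0|+|\beta|\lesssim\omega(\tau_0).
\end{equation}

\emph{Step 3. The case $k=1$.}
By \eqref{8.10}, $2\bp\in\cP$. From \eqref{6.7} and \eqref{8.8}, $\dot\cG\leq-c\,\cG+C\omega^2$. Since $|\dot\omega|\leq3\omega/(2\tau_0)$ and $\tau_0$ is large, this and \eqref{8.4} give $\cG\leq C\omega^2$. So $d\lesssim\theta^{3/2}$ by \eqref{8.9}.

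Now \eqref{6.10} yields $\frac d{d\tau}(-1/a)=8+O(\tau^{-1/2})$, and $-1/a(\tau_0)=8\tau_0+O(1)$. Hence $a=-\theta(1+O(\tau^{-1/2}))$. On the sphere $r=10$, \eqref{3.6} gives
\begin{equation}\label{8.11}
w-1=88a+O(d)\in(-1,0).
\end{equation}

\emph{Step 4. The case $k=2$.}
Let $\psi=w-1$ and $q=30/29$. By \eqref{8.5}, $\|\psi\|_\rho\lesssim d+|a|\lesssim\theta^{2/3}$ and $\|\psi\|_{L^3_\rho}\lesssim1$. H\"older's inequality gives
\[
\|N(\psi)\|_{L^q_\rho}\leq\|\psi\|_{L^{2q}_\rho}^2
\leq\|\psi\|_\rho^{9/5}\|\psi\|_{L^3_\rho}^{1/5}\lesssim\theta^{6/5}.
\]
Since $(A_z+1)h_2=-h_2$, the function $\tilde\psi=\psi+\theta h_2$ solves
\begin{equation}\label{8.12}
\tilde\psi_\tau=(A_z+1)\tilde\psi+N(\psi).
\end{equation}
Thus $\dot a_i=(1-i)a_i+O(\theta^{6/5})$ for $i=0,1$. We integrate backward from $a_i(\tau_1)=0$ to get
\[
|a_0|+|a_1|\lesssim\theta^{6/5}.
\]
This proves $|a|\leq\theta/2$. With \eqref{8.3} it also gives $|\alpha|\lesssim\epsilon^{6/5}$, so $2\bp\in\cP$ by \eqref{8.10}.

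For the other modes, Duhamel's formula, \eqref{3.8} and \eqref{8.3} give
\[
\|\Pi\tilde\psi(\tau)\|_{L^q_\rho}\lesssim\epsilon^3e^{-(\tau-\tau_0)}+\int_{\tau_0}^\tau e^{-(\tau-s)}e^{-\frac65s}ds\lesssim\epsilon^{1/5}\theta.
\]
Therefore $\|\tilde\psi\|_{L^q_\rho}\lesssim\epsilon^{1/5}\theta$.

In the annulus $9<r<11$, we have $|N(\psi)|\lesssim\theta^{4/3}$ by \eqref{3.6}, and $|\tilde\psi(\tau_0)|\lesssim\epsilon^{6/5}$. We apply the local $L^q$--$L^\infty$ estimate for linear parabolic equations (\cite{Lieberman}) to \eqref{8.12}. Since $h_2>0$ at $r=10$, on this sphere we obtain
\begin{equation}\label{8.13}
w-1=-\theta\,(h_2+O(\epsilon^{1/5}))\in(-1,0).
\end{equation}

We still have to improve the bound for $d$. The estimates above give $\|g\|_{L^q_\rho}\lesssim\theta+\mu_1\lesssim\omega$. Since $H^2_\rho\subset H^1_\rho$ is compact, for every $\eta>0$ we have $\no g\leq\eta\nt g+C_\eta\|g\|_{L^q_\rho}$. For a suitable $\eta$, \eqref{6.5}, \eqref{6.7} and \eqref{8.8} then give $\cG\leq\frac12D^2+C\omega^2$, that is,
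\[
\dot\cG\leq-2\cG+C\omega^2.
\]
As $\omega^2$ is a multiple of $e^{-7\tau/5}$, this and \eqref{8.4} yield $\cG\leq C\omega^2$. By \eqref{8.9}, $d\lesssim\omega\leq\epsilon^{1/3}\theta^{2/3}$.

\emph{Step 5. The exterior bound.}
The constants $\pm1$ solve \eqref{3.9}. By \eqref{8.2}, \eqref{8.11}, \eqref{8.13} and the comparison principle, $|w|\leq1$ for $r\geq10$. For $1\leq r\leq10$, \eqref{3.6} gives $|w-1|\lesssim d+|a|$. All the bounds in \eqref{8.6} now follow if $\tau_0$ is large.
\end{proof}

\section{Proof of theorems}\label{S9}
\subsection{Proof of Theorem \ref{Thm1} (i)--(iv)}
We apply Lemma \ref{L7.1}, and fix a large $\tau_*$ such that $w\in\cT$ for $\tau\geq\tau_*$ and $\int_{\tau_*}^\infty D^2\leq1$. Here $o(1)$ refers to $\tau\to\infty$. If $J=0$, then Lemma \ref{L6.4} shows that $w$ is bounded, so the blowup is of type I. Hence $J\geq1$. We put
\[
\lambda_j=\mu_j\sqrt{T-t},\qquad
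S_j=\int_{\tau_*}^\tau\frac{d\tau'}{\mu_{j-1}^2}=\int_{t_0}^t\frac{ds}{\lambda_{j-1}^2},
\]
where $t_0$ corresponds to $\tau_*$ and $\lambda_0=\sqrt{T-t}$. Then $S_j\to\infty$ and $S_{j-1}=o(S_j)$.

By the Schwarz inequality, the integral of the error term in \eqref{6.12} is $O(S_j^{1/2}+1)$. So \eqref{6.8} and \eqref{6.11} give
\begin{equation}\label{9.1}
\log\mu_1=\Big(\frac12+\frac54\iota_1\kappa+o(1)\Big)S_1,\qquad
\log\mu_j=\Big(\frac54\iota_j\iota_{j-1}+o(1)\Big)S_j\quad(j\geq2).
\end{equation}
All the $\mu_j$ tend to zero. This forces $\kappa=1$, $\iota_1=-1$ and $\iota_j=-\iota_{j-1}$. We obtain (i) with $\varphi=ah_1+g$. We also obtain (iii), because $\tau=o(S_j)$ for $j\geq2$.

Next we use Lemma \ref{L7.2}. In both of its cases $d\lesssim\tau^{-3/2}$, while $|\log\mu_1|\lesssim\tau$. So $X_1-\log\mu_1\to0$ by \eqref{6.11}. Equation \eqref{6.12} reads
\[
\dot X_1=-\frac34+15a+O(D+D^2),
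\]
and the error is integrable. Hence $\log\mu_1+\frac34\tau+\frac{15}8\log\tau$ converges in case (A), and $\log\mu_1+\frac34\tau$ converges in case (B). The bounds for $\varphi$ follow from Lemma \ref{L7.2} and \eqref{7.1}. This proves (ii).

We turn to (iv). Lemma \ref{L6.4} gives $\|u(t)\|_\infty\lesssim\lambda_J^{-2}$. By \eqref{6.9} and \eqref{7.1}, $\lambda_J$ changes by a factor $1+o(1)$ on $[t-\lambda_J(t)^2,t]$. So $\|\nabla u(t)\|_\infty\lesssim\lambda_J^{-3}$. On the other hand, \eqref{3.6} and Lemma \ref{L3.1} give
\[
|\lambda_J^2u(\lambda_Jy,t)-\iota_J\Q(y)|\leq o(1)(1+|y|^{-2}).
\]
Together these show that the left-hand side tends to zero uniformly. Thus $\lambda_J^2\|u\|_\infty\to1$.

Let $J\geq2$. Then $\log\|u\|_\infty\sim\frac52S_J$. For $j\geq3$, \eqref{9.1} gives
\[
\frac{dS_j}{dS_{j-1}}=\frac{\mu_{j-2}^2}{\mu_{j-1}^2}=\exp\Big(\Big(\frac52+o(1)\Big)S_{j-1}\Big),
\]
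so that $\log S_j\sim\frac52S_{j-1}$. By induction, $\log^{(J-1)}\|u\|_\infty\sim\frac52S_2$. Finally (ii) implies $S_2\sim\frac23\mu_1^{-2}=\frac23(T-t)\lambda_1^{-2}$. This proves (iv).

\subsection{Energy value}
We prove Theorem \ref{Thm1} (v). In selfsimilar variables, the energy identity gives
\[
E(u(t_0))-E(u(t))=\int_{t_0}^t\!\!\int_{\R^6}u_t^2\,dx\,ds
\geq\int_{\tau_*}^\tau\!\int_{1<r<2}\Big(w_\tau+w+\frac z2\cdot\nabla w\Big)^2dz\,d\tau'.
\]
By (i), $w+\frac z2\cdot\nabla w\to1$ in $L^2(1<r<2)$. Since $\int^\infty D^2<\infty$, the right-hand side is at least $c\tau-C$. Hence $E(u(t))\to-\infty$, and the proof of Theorem \ref{Thm1} is complete.

\subsection{Proof of Theorem \ref{Thm2}}
We use the notation of Section \ref{S8}, and regard $\Phi(\bp,\tau_1)$ as a continuous map $\cO\to\R^{k+J}$.

For each $S<\infty$, the zeros of $\Phi$ with $\tau_1\leq S$ form a compact subset of $\cO$. Indeed, let $(\bp_n,\tau_n)$ be such zeros, converging to $(\bp,\tau_1)$. By Lemma \ref{L8.1}, $\bp\in\cP$, and the solutions $w_{\bp_n}$ are uniformly bounded on $[\tau_0,\tau_n]$, with scales bounded from below. So $w_\bp$ exists beyond $\tau_1$ and satisfies \eqref{8.6} on $[\tau_0,\tau_1]$. Hence $(\bp,\tau_1)\in\cO$.

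By the homotopy invariance of the Brouwer degree on varying domains, the degree of $\Phi(\cdot,\tau_1)$ at $0$ on the slice $\{\bp:(\bp,\tau_1)\in\cO\}$ does not depend on $\tau_1$. For $\tau_1=\tau_0$ the slice is $\cP$, and the degree is $1$ by \eqref{8.3}. So for every $\tau_1\geq\tau_0$ there is a zero $(\bp(\tau_1),\tau_1)\in\cO$.

Let $\bp$ be a limit point of $\bp(\tau_1)$ as $\tau_1\to\infty$. By Lemma \ref{L8.1}, $w_\bp$ exists on $[\tau_0,\infty)$ and satisfies \eqref{8.6} there. In particular $d\to0$. Thus $\mu_J\to0$ and $\|w_\bp(\tau)\|_\infty\to\infty$. The corresponding solution $u$ has a type II blowup at $T=e^{-\tau_0}$, and $u_0\in H^1\cap L^\infty$ by \eqref{8.1}.

Since $d\to0$, the decomposition of Lemma \ref{L7.1} for this solution is the present one, with $\kappa=1$ and $J$ bubbles. The bound for $a$ in \eqref{8.6} selects case (A) of Lemma \ref{L7.2} if $k=1$, and case (B) if $k=2$. Finally, the symmetry $u\mapsto\pm s^2u(sx,s^2t)$ adjusts the sign $\iota$ and multiplies $L$ by $s^{3/2}$. This completes the proof.

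\end{document}
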